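\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}

\begin{document}

\title[Codimension four regularity for $J$-holomorphic maps]{Codimension four regularity for stationary $J$-holomorphic maps and the Rivi\`ere--Tian conjecture}
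\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the whole singular set of a stationary $J$-holomorphic map, from a smooth almost Hermitian manifold of real dimension $2m$ into any closed almost Hermitian manifold, is $(2m-4)$-rectifiable and has locally finite $\HH^{2m-4}$-measure. For almost K\"ahler targets the same holds for locally approximable maps, which proves a conjecture of Rivi\`ere and Tian for this class. For these targets we also show that the $r$-neighborhood of the singular set has volume $O(r^4)$ and that the map is locally in $W^{1,p}$ for some $p>2$. The codimension is optimal. For non-K\"ahler complex targets, the codimension four bound fails without stationarity.
\end{abstract}

\subjclass[2020]{53C43, 32Q60, 58E20}
\keywords{$J$-holomorphic map, Singular set, Hausdorff measure, Rectifiability, Positive current}
\maketitle
\tableofcontents

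\section{Introduction}

\subsection{Background and motivation}
A meromorphic map between complex manifolds is holomorphic outside an analytic set of real codimension four. This paper concerns the counterpart of this fact for almost complex structures, where holomorphic coordinates are not available.

Throughout, $(M^{2m},g,j)$, $m\ge2$, and $(N,h,J)$ are smooth almost Hermitian manifolds without boundary, with fundamental forms $\omega=g(j\cdot,\cdot)$ and $\omega_N=h(J\cdot,\cdot)$. The target is compact and isometrically embedded in $\R^L$. The domain need not be compact. We write $E(u)=\int_M|du|^2$.

\begin{definition}
A map $u\in H^1_{\rm loc}(M,N)$ is weakly $J$-holomorphic if $du\circ j=J(u)\circ du$ almost everywhere. Such a map is stationary if it is critical for the energy under compactly supported variations of the domain. It is locally approximable if it is locally a strong $H^1$ limit of smooth maps into $N$.
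\end{definition}

Let $\sing(u)$ be the complement of the largest open set on which $u$ is smooth. The regularity theory starts from the following result of Wang; another proof is given in \cite{GLW}.

\begin{Thm}[{\cite[Theorem 1.1]{Wang}}]\label{thm:Wang}
A weakly $J$-holomorphic map is smooth in $B_{r/2}(x)$ if
$\sup_{y,s}s^{2-2m}\int_{B_s(y)\cap B_r(x)}|du|^2$ is below a positive threshold determined by $N$ and the local geometry of $M$.
\end{Thm}

For stationary maps, Wang deduced that $\HH^{2m-2}(\sing(u))=0$. Guo--Liu--Wang \cite{GLW} then applied the method of Naber--Valtorta \cite{NV} to the strata defined by the symmetries of tangent maps. They obtained rectifiability of the $k$-th stratum in dimension $2\lfloor k/2\rfloor$, and the corresponding volume estimates for the quantitative strata. These strata do not exhaust the singular set. As noted in \cite{Can}, the map $[z_1:z_2^2]$ is singular at the origin, although its tangent map there is constant.

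Rivi\`ere and Tian conjectured that the whole singular set has locally finite $\HH^{2m-4}$-measure \cite{RT1,RT2}; see also \cite{CR}, where the conjecture is stated for locally approximable maps. For a complex domain and a K\"ahler target it follows from Shiffman's theorem on separately meromorphic maps \cite{Shi}. In \cite{RT1} it was proved for locally approximable maps into projective varieties when $m=2$. The best result known to us in higher dimensions is due to Caniato.

\begin{Thm}[{\cite[Theorems 1.3 and 1.4]{Can}}]\label{thm:Can}
Let $N$ be a complex projective space and let $u$ be weakly $J$-holomorphic. If $d(u^*\omega_N)=0$ in distributions, then $\sing(u)$ is countably $(2m-4)$-rectifiable. The condition $d(u^*\omega_N)=0$ holds automatically if $j$ is real analytic.
\end{Thm}

The proof of rectifiability applies the regularity theory of semicalibrated currents \cite{Spo,MPSS} to preimages of hyperplanes. It is therefore tied to projective targets, and it gives only $\sigma$-finiteness. Local finiteness for $m>2$ is listed as open in \cite{Can}, even for real analytic $j$.

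\medskip
\noindent\textbf{Question.} \emph{Is the whole singular set $(2m-4)$-rectifiable, with locally finite $\HH^{2m-4}$-measure, in every dimension and for general targets?}

\subsection{Main results}
For stationary maps the answer is yes, with no assumption on the target.

\begin{theorem}[Optimal size and rectifiability]\label{thm:main}
Let $u\in H^1_{\rm loc}(M^{2m},N)$ be a stationary $J$-holomorphic map.
\begin{enumerate}
\item[\upshape(i)] $\HH^{2m-4}(\sing(u)\cap K)<\infty$ for every compact $K\subset M$. In particular, $\sing(u)$ is discrete if $m=2$.
\item[\upshape(ii)] There are countably many $C^\infty$ submanifolds $Y_i\subset M$ of dimension $2m-4$ such that $\HH^{2m-4}$-almost every $x\in\sing(u)$ lies on some $Y_i$ with $j(T_xY_i)=T_xY_i$.
\end{enumerate}
\end{theorem}

For almost K\"ahler targets we can replace stationarity by the condition $d(u^*\omega_N)=0$, which every locally approximable map satisfies, and we obtain more. Let $B_r(A)$ denote the $r$-neighborhood of a set $A$.

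\begin{theorem}[Optimal volume estimates]\label{thm:symp}
Assume $d\omega_N=0$. Let $u\in H^1_{\rm loc}(M^{2m},N)$ be weakly $J$-holomorphic, and suppose that $u$ is stationary or that $d(u^*\omega_N)=0$ in distributions. Then the conclusions of Theorem \ref{thm:main} hold, as do the following.
\begin{enumerate}
\item[\upshape(i)] For every compact $K\subset M$ there is $C=C(u,K)$ such that
\[
\vol\bigl(B_r(\sing(u))\cap K\bigr)\le Cr^4\qquad\text{for all }r>0.
\]
\item[\upshape(ii)] For every compact $K\subset M$ there is $p>2$ with $du\in L^p(K)$.
\item[\upshape(iii)] If $M$ is closed and $d(\omega^{m-2})=0$, for example if $m=2$ or $M$ is almost K\"ahler, then $\vol(B_r(\sing(u)))\le C\,E(u)^2r^4$ with $C$ independent of $u$.
\end{enumerate}
\end{theorem}

By Theorem \ref{thm:Can}, these conclusions apply to every weakly $J$-holomorphic map from a real analytic almost complex manifold into a projective space.

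Rational maps into $\CP^1$ show that the statements are sharp. The singular set of $[z_1:z_2]$ has codimension four. The map $[z_1:z_2^k]$ is not in $W^{1,2+2/k}_{\rm loc}$, so $p$ must depend on $u$. For a polynomial $P$ and small $\ep$, the map $[z_1:\ep P(z_2)]$ has energy bounded independently of $P$ on the unit ball, so the constant in (i) cannot depend on the local energy alone. A generic pencil of degree $k$ on $\CP^m$ has energy proportional to $k$ and a base locus of volume proportional to $k^2$, which matches (iii).

For arbitrary targets, the equation alone does not give codimension four. The next statement is a variant of the examples of Kato and Ivashkovich \cite{Iva}.

\begin{proposition}\label{prop:example}
For every $\delta<2$ there are a compact complex threefold $N$ and a weakly holomorphic map $u\in H^1(\CP^2,N)$ with $\dim_{\HH}\sing(u)>\delta$.
\end{proposition}

Two questions are not settled here. We do not know whether Theorem \ref{thm:symp}(i) holds for stationary maps into every target when $m\ge3$. We also do not know whether $d(u^*\omega_N)=0$ is automatic for almost K\"ahler targets; for projective targets and smooth $j$ this is asked in \cite{Can}.

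We now describe the proofs. The stress-energy tensor of $u$ is nonnegative and Hermitian, so it behaves like a diffuse complex hypersurface. We bound its self-intersection at any given scale by a Newtonian energy of the measure $|du|^2\,d\vol$. This is a local form of the Hodge index inequality. It is analogous to the definition of $(dd^c\phi)^2$ for $\phi\in W^{1,2}$ by Bedford--Taylor \cite{BT}, which Pli\'s \cite{Pli} studied on almost complex surfaces. The self-intersection controls the tangential gradient of a function $f$ that is essentially the logarithm of the inverse regularity scale. A De Giorgi iteration, based on an isoperimetric argument in the spirit of Allard \cite{All}, shows that the Newtonian energy is finite. Since $f$ has logarithmic poles along $\sing(u)$, a capacity argument then bounds the measure of this set.

For rectifiability we use foliations by holomorphic discs, as in \cite{RT1,Bel}. The obstruction to filling the boundary values of $u$ by a small holomorphic disc is a smooth function on the space of leaves. Where it vanishes to finite order, its leading term produces a holomorphic polynomial, and we argue as for nodal sets of first order systems \cite{Bar}. Where it vanishes to infinite order, $f$ grows faster than any multiple of the logarithm, and such points form a null set. The volume estimates come from a closed positive $(2,2)$-current whose Lelong numbers are bounded below on $\sing(u)$. The model for this step is Demailly's self-intersection inequality \cite{Dem}.

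\medskip
\noindent\textbf{Organization of this paper.}
Section \ref{sec:basic} contains the monotonicity formulas and the definition of $f$. The self-intersection estimate is proved in Section \ref{sec:quad} and the measure bound in Section \ref{sec:size}. Section \ref{sec:rect} treats rectifiability, and Section \ref{sec:current} treats almost K\"ahler targets. The main results are assembled in Section \ref{sec:proofs}.

\medskip
\noindent\textbf{Notation of this paper.}
We put $n=2m$, $\Sigma=\sing(u)$, $\Omega=\omega^{m-2}/(m-2)!$ and $d^c\phi=-d\phi\circ j$. The distance from a center $x$ is $\rho=\rho_x$, and $\D_t\subset\C$ is the disc of radius $t$. Constants $c,C>0$ may depend on $u$, but not on the scales and points under consideration. A constant is called \emph{geometric} if it does not depend on $u$.

\section{Basic properties}\label{sec:basic}

\subsection{The stress-energy tensor}
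A symmetric $2$-tensor $P$ is \emph{Hermitian} if $P(j\cdot,j\cdot)=P$. It then has eigenvalues $\lambda_1,\dots,\lambda_m$, each repeated twice. For Hermitian tensors set
\[
S(P)=\tfrac12(\tr P)g-P,\qquad Q(P,P')=\langle S(P),P'\rangle=\tfrac12\tr P\,\tr P'-\langle P,P'\rangle ,
\]
and $Q(P)=Q(P,P)=4\sum_{i<l}\lambda_i\lambda_l$. If $P,P'\ge0$, then $S(P)\ge0$ and $Q(P,P')\ge0$. If $P$ has complex rank one, then $Q(P)=0$.

For a weakly $J$-holomorphic map $u$, put
\[
T=u^*h,\qquad S=S(T),\qquad e=\tfrac12|du|^2,\qquad \mu=e\,d\vol,\qquad\tau=u^*\omega_N=T(j\cdot,\cdot).
\]
The tensors $T$ and $S$ are Hermitian and nonnegative, $S+T=eg$, and $\tr S=(n-2)e$. In particular $|S\xi|^2\le e\,S(\xi,\xi)$ and $|T\xi|^2\le e\,T(\xi,\xi)$.

\begin{lemma}\label{lem:div}
If $u$ is stationary, or if $d\tau=0$, then there is a smooth bilinear bundle map $\mathcal A$, determined by $(g,j)$, such that
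\begin{equation}\label{eq:div}
\int\langle S,\nabla X\rangle=\int\mathcal A(T,X)
\end{equation}
for all smooth compactly supported vector fields $X$.
\end{lemma}

\begin{proof}
Stationarity is \eqref{eq:div} with $\mathcal A=0$. For the second case, diagonalize $T$ at a point in an orthonormal basis $\{v_i,jv_i\}$. Every $2$-form $\beta$ satisfies $\beta\wedge\tau\wedge\Omega=\sum_i(e-\lambda_i)\beta(v_i,jv_i)\,d\vol$. Moreover, $d(\iota_X\omega)(v,jv)$ equals $\langle\nabla_vX,v\rangle+\langle\nabla_{jv}X,jv\rangle$, up to a term bilinear in $\nabla j$ and $X$. Thus
\begin{equation}\label{eq:wedge}
d(\iota_X\omega)\wedge\tau\wedge\Omega=\bigl(\langle S,\nabla X\rangle+\mathcal A_0(T,X)\bigr)d\vol
\end{equation}
with $\mathcal A_0$ smooth and bilinear. Now test $d\tau=0$ against $\iota_X\omega\wedge\Omega$.
\end{proof}

\emph{Until the end of Section \ref{sec:rect}, we assume only that $u$ is weakly $J$-holomorphic and satisfies \eqref{eq:div}.} We fix a point of $M$ and dilate the metric. We may then work in normal coordinates on a ball $B_{100}$ about this point, where $(g,j)$ is as close to the standard structure of $\C^m$ as we wish, with any fixed number of derivatives. We fix a smooth orthonormal frame $V_1,\dots,V_n$ with $jV_{2i-1}=V_{2i}$, close to the coordinate frame, and use it to identify tensors at different points.

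\subsection{Monotonicity formulas}
Fix a smooth nonincreasing function $\varphi$ with $\varphi=1$ on $[0,\frac12]$ and $\varphi=0$ on $[1,\infty)$. For a weight $0\le w\in L^1(\mu)$, a point $x\in B_{50}$ and $s\le40$, set
\[
\Psi_w(x,s)=s^{2-n}\int w\,\varphi(\rho/s)\,d\mu,\qquad X_{x,s}=\varphi(\rho/s)\,\rho\nabla\rho .
\]
We have $\nabla(\rho\nabla\rho)=g+O(\rho^2)$ and $S(\nabla\rho,\nabla\rho)=e-|\partial_\rho u|^2$. Therefore
\begin{equation}\label{eq:radial}
s^{2-n}\int w\langle S,\nabla X_{x,s}\rangle=-s\,\partial_s\Psi_w+s^{2-n}\int w\,\frac\rho s\Bigl|\varphi'\Bigl(\frac\rho s\Bigr)\Bigr|\,|\partial_\rho u|^2+O(s^2\Psi_w).
\end{equation}
If $w$ is smooth, then \eqref{eq:div} with $X=wX_{x,s}$ bounds the left side by $s^{3-n}\int_{B_s(x)}|S\nabla w|+Cs\Psi_w$. Integration in $s$ gives
\begin{equation}\label{eq:weighted}
\Psi_w(x,s)\le C\Psi_w(x,t)+C\int_s^tr^{2-n}\int_{B_r(x)}|S\nabla w|\,dr,\qquad s\le t\le1 .
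\end{equation}
For $w=1$ we find that $\theta(x,s):=\exp(C_0s)\Psi_1(x,s)$ is nondecreasing in $s$, for a geometric constant $C_0$, and that
\begin{equation}\label{eq:Morrey}
\mu(B_s(x))\le Cs^{n-2}\quad(s\le20),\qquad\int_{B_{20}(x)}\rho^{2-n}|\partial_\rho u|^2\le C .
\end{equation}

\begin{lemma}\label{lem:eps}
There are geometric constants $\ep_0,C>0$ such that, if $s\le1$ and $\theta(x,s)\le\ep_0$, then $u$ is smooth on $B_{s/20}(x)$ and $s|du|+s^2|\nabla du|\le C$ there.
\end{lemma}

\begin{proof}
Monotonicity gives $\theta(y,r)\le C\ep_0$ for $y\in B_{s/4}(x)$ and $r\le s/4$. By Theorem \ref{thm:Wang}, $u$ is smooth on $B_{s/8}(x)$. Differentiating the equation expresses $\Delta_gu$ as a quadratic polynomial in $du$ with smooth coefficients, and $|\Delta_gu|\le C(|du|^2+|du|)$.

If the gradient bound failed on $B_{s/16}(x)$, the usual choice of a point and a scale would give a rescaled map on the unit ball with $|du(0)|=1$, $|du|\le2$ and energy at most $C\ep_0$. For small $\ep_0$ this contradicts the interior $C^{1,1/2}$ estimate. Schauder theory then bounds $\nabla du$.
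\end{proof}

Thus $\theta(x,s)>\ep_0$ for $x\in\Sigma$ and $s\le 1$. Since $e\in L^1$, it follows that $\HH^{n-2}(\Sigma)=0$.

\subsection{The number of concentration scales}
Let $\eta$ be smooth and nondecreasing, with $\eta=0$ on $[0,\ep_0/2]$ and $\eta=1$ on $[\ep_0,\infty)$. On $B_{50}$ define
\[
f_k=\eta\bigl(\theta(\cdot,2^{-k})\bigr),\qquad f^K=\sum_{k=1}^Kf_k,\qquad f=\sum_{k=1}^\infty f_k .
\]
The functions $f_k$ are smooth and nonincreasing in $k$, and $|\nabla f_k|\le C2^k$. We have $\Sigma=\{f=\infty\}$.

\begin{lemma}\label{lem:f}
There is a geometric integer $k_0\ge1$ with the following properties.
\begin{enumerate}
\item[\upshape(i)] If $k>k_0$ and $f_k(x)>0$, then $f_{k-k_0}=1$ on $B_{2^{-k}}(x)$.
\item[\upshape(ii)] At each point, at most $k_0$ of the gradients $\nabla f_k$ are nonzero, and $\min(f,K)-k_0\le f^K\le\min(f,K)$.
\item[\upshape(iii)] If $x\notin\Sigma$, then $|du|\le C2^{f(x)}$, $|\nabla du|\le C4^{f(x)}$ and $f\le f(x)+C$ on the ball of radius $c2^{-f(x)}$ about $x$.
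\item[\upshape(iv)] $\int_{B_{20}(x)}(\rho+2^{-K})^{2-n}\,d\mu\le C(1+f^K(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $f_{k-k_0}(y)<1$ for some $y\in B_{2^{-k}}(x)$. For large $k_0$, Lemma \ref{lem:eps} gives $\theta(x,2^{-k})\le C4^{-k_0}<\ep_0/2$. This proves (i). Hence at most $k_0$ of the numbers $f_k(x)$ lie in $(0,1)$, which gives (ii). For $k=\lfloor f(x)\rfloor+1$ we have $f_k(x)<1$, so (iii) follows from Lemma \ref{lem:eps} and (i). For (iv), sum over dyadic annuli, using \eqref{eq:Morrey} at scales above $c2^{-f(x)}$ and (iii) at smaller scales.
\end{proof}

\section{The self-intersection estimate}\label{sec:quad}

We measure the self-intersection of $T$ at scale $2^{-k}$ by
\[
q_k(x)=2^{kn}\int_{B_{2^{-k}}(x)}Q\bigl(T(x),T(y)\bigr)\,dy\ \ge0 .
\]
The trivial bound is $q_k\le C4^ke$. The following proposition gains almost the whole factor $4^k$.

\begin{proposition}\label{prop:quad}
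For $x_0\in B_{10}$ and $2^{-k}\le\sigma\le1$,
\[
\int_{B_\sigma(x_0)}q_k\le C\sigma^{-2}\int_{B_{5\sigma}(x_0)}(1+f^k)\,d\mu .
\]
\end{proposition}

\begin{proof}
Dilate by $1/\sigma$ about $x_0$ and put $r=2^{-k}/\sigma\le1$. We shall prove that the dilated map satisfies
\begin{equation}\label{eq:quad}
r^{-n}\int_{B_1}\int_{B_r(x)}Q(T(x),T(y))\,dy\,dx\le C\iint_{B_5\times B_5}(|x-y|+r)^{2-n}\,d\mu\,d\mu .
\end{equation}
Undoing the dilation and applying Lemma \ref{lem:f}(iv) then gives the proposition.

We use one elementary fact twice. If $\mathcal P$ is a scalar pseudodifferential operator of order three with purely imaginary principal symbol, then $\mathcal P+\mathcal P^*$ has order two. Hence
\begin{equation}\label{eq:parity}
|\operatorname{Re}\langle\mathcal P\phi,\phi\rangle_{L^2}|\le C\|\phi\|_{H^1}^2 ,
\end{equation}
where $C$ depends on finitely many symbol seminorms.

\emph{Step 1: regularization.} In the frame $\{V_i\}$, equation \eqref{eq:div} reads $\mathcal LT=0$, where
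\[
(\mathcal LP)_l=\sum_iV_i\bigl(S(P)_{il}\bigr)+(\mathcal A'P)_l
\]
and $\mathcal A'$ is smooth. Extend the frame, the metric and $\mathcal A'$ from $B_5$ to $\R^n$, with constant coefficients outside a fixed ball. All bounds on the coefficients are uniform in $x_0$ and $\sigma$. In this proof, integrals and adjoints refer to Lebesgue measure.

Choose cutoffs $\zeta\in C_c^\infty(B_3)$ and $\chi\in C^\infty_c(B_5)$ with values in $[0,1]$, equal to $1$ on $B_2$ and $B_4$ respectively. Let $\mathcal M=(1-r^2\Delta)^{-n}$, where $\Delta$ is the Euclidean Laplacian acting on components. This is convolution with $r^{-n}G(\cdot/r)$, where the Bessel kernel $G$ is positive, continuous and exponentially decaying. The tensor
\[
P=\mathcal M(\chi T)\in H^5(\R^n)
\]
is Hermitian and nonnegative. Expanding $Q(P)$ as a double integral of nonnegative terms, we see that the left side of \eqref{eq:quad} is at most $C\int\zeta^2Q(P)$. Put
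\[
\mathcal N=\|P\|_{H^{-1}}+\|T\|_{L^1(B_5)} .
\]
The kernel of $(1-\Delta)^{-1}\mathcal M^2$ is at most $C(|x|+r)^{2-n}$, so $\mathcal N^2$ is bounded by the right side of \eqref{eq:quad}. It remains to show that $\int\zeta^2Q(P)\le C\mathcal N^2$.

We have
\begin{equation}\label{eq:LP}
\mathcal LP=\mathcal M\mathcal L(\chi T)+\mathcal BP,\qquad
\mathcal B=\mathcal M[\mathcal M^{-1},\mathcal L]=\sum_{i=1}^n\binom ni r^{2i}\mathcal M\,[(-\Delta)^i,\mathcal L].
\end{equation}
The function $\mathcal L(\chi T)$ is bounded by $C|T|$ and supported in $B_5\setminus B_4$. Hence $\|\zeta\mathcal M\mathcal L(\chi T)\|_{L^2}\le C\mathcal N$. Each $[(-\Delta)^i,\mathcal L]$ is a real differential operator of order at most $2i$. The real multipliers $r^{2i}(1+r^2|\xi|^2)^{-n}$ are bounded in the symbol class $S^{-2i}$, uniformly in $r\le1$. Thus $\mathcal B$ has order zero and a \emph{real} principal symbol, with bounds independent of $r$.

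\emph{Step 2: comparison with a Hessian.} Solve $(\Delta_g-1)\phi=\tr P$ on $\R^n$, so that $\|\phi\|_{H^1}\le C\mathcal N$. Let $H$ be the orthogonal projection of the matrix $(V_iV_l\phi)$ onto the Hermitian matrices, and put $R=P-H$. Then $|\tr R|\le C(|\phi|+|\nabla\phi|)$ and $\|R\|_{H^{-1}}\le C\mathcal N$. Since
\[
Q(P)-2Q(P,H)+Q(H)=Q(R)=\tfrac12(\tr R)^2-|R|^2,
\]
we obtain
\begin{equation}\label{eq:index}
\int\zeta^2\bigl(Q(P)+|R|^2\bigr)\le2\int\zeta^2Q(P,H)-\int\zeta^2Q(H)+C\mathcal N^2 .
\end{equation}

Write $\int\zeta^2Q(H)=\langle\mathcal P\phi,\phi\rangle$, with $\mathcal P$ a real differential operator of order at most four. Its symbol of order four is $\zeta^2Q\bigl(\frac12(\xi\otimes\xi+j\xi\otimes j\xi)\bigr)$. This vanishes, because the argument has complex rank one. So $\mathcal P$ is a real differential operator of order at most three, and \eqref{eq:parity} gives $|\int\zeta^2Q(H)|\le C\mathcal N^2$.

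\emph{Step 3: the mixed term.} Since $S(P)$ is Hermitian, $Q(P,H)=\sum S(P)_{il}V_iV_l\phi$. Integrate by parts and use \eqref{eq:LP}. With $V\phi=(V_l\phi)_l$, this gives
\[
\int\zeta^2Q(P,H)=\langle\zeta\mathcal B'P,V\phi\rangle+O(\mathcal N^2),
\]
where $\mathcal B'$ is $-\zeta\mathcal B$ plus multiplication by a smooth real matrix. Insert $P=H+R$. The operator $\phi\mapsto V^*\zeta\mathcal B'H$ has order three and purely imaginary principal symbol. By \eqref{eq:parity}, the contribution of $H$ is $O(\mathcal N^2)$. The commutator $[\zeta,\mathcal B']$ has order $-1$, so
\[
\|\zeta\mathcal B'R\|_{L^2}\le C\|\zeta R\|_{L^2}+C\|R\|_{H^{-1}} .
\]
Hence the contribution of $R$ is at most $C\mathcal N\|\zeta R\|_{L^2}+C\mathcal N^2$. By Young's inequality, the term containing $\zeta R$ can be absorbed in the left side of \eqref{eq:index}.
\end{proof}

The self-intersection controls the derivatives of $f_k$ in the directions seen by $S$.

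\begin{lemma}\label{lem:grad}
We have $S(\nabla f_k,\nabla f_k)\le C(e+q_k)$ almost everywhere in $B_{10}$. Consequently, for all $k\ge1$, $0<\sigma\le1$ and $t+\sigma\le10$,
\begin{equation}\label{eq:Cacc}
\int_{B_t}S(\nabla f_k,\nabla f_k)\le C\sigma^{-2}\int_{B_{t+\sigma}}(1+f^k)\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Put $s=2^{-k}$ and $\psi(x,y)=\varphi(\dist(x,y)/s)$. Let $X=\sum\xi_iV_i$ for a constant unit vector $\xi$. Then $|(X_x+X_y)\psi|\le C$. Since $eg=S+T$, equation \eqref{eq:div} for the field $\psi(x,\cdot)X$ gives
\[
\int X_x\psi\,d\mu(y)=-\int T(\nabla_y\psi,X)\,dy+O\bigl(\mu(B_s(x))\bigr).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:Morrey},
\[
|Xf_k(x)|^2\le C+Cs^{-n}\int_{B_s(x)}T(y)(\xi,\xi)\,dy .
\]
Apply this to an orthonormal eigenbasis of $S(x)$, multiply by the eigenvalues and add. Since $\langle S(x),T(y)\rangle=Q(T(x),T(y))$, the pointwise bound follows.

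If $2^{-k}\le\sigma/5$, cover $B_t$ by balls of radius $\sigma/5$ with bounded overlap and apply Proposition \ref{prop:quad}. Otherwise $|\nabla f_k|\le C/\sigma$. In both cases we obtain \eqref{eq:Cacc}.
\end{proof}

\section{Measure of the singular set}\label{sec:size}

\subsection{Integrability of $f$}
We first show that the right side of \eqref{eq:Cacc} stays bounded as $k\to\infty$.

\begin{proposition}\label{prop:L1}
We have $\int_{B_8}f\,d\mu<\infty$. Consequently, for all $k,K\ge1$,
\begin{equation}\label{eq:energy}
\int_{B_7}q_k\le C,\qquad\int_{B_7}S(\nabla f^K,\nabla f^K)\le CK .
\end{equation}
\end{proposition}

\begin{proof}
Put $\alpha=1/(n-2)$ and $b(K,t)=K^{-1}\int_{B_t}(1+f^K)\,d\mu$. Since $\mu(\Sigma)=0$, dominated convergence gives $b(K,10)\to0$ as $K\to\infty$.

\emph{Step 1: an isoperimetric inequality.} Let $K\ge2k_0$, $2^{-K}\le\sigma\le1$ and $9\le t\le10$. We claim that, if $b=b(K,t)$ is small enough, the set $A=B_{t-\sigma}\cap\{f\ge3K\}$ satisfies
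\begin{equation}\label{eq:iso}
\mu(A)\le C\sigma^{-1}b^{1+\alpha}.
\end{equation}
Let $\zeta$ be a cutoff supported in $B_{t-\sigma/3}$, equal to $1$ on $B_{t-2\sigma/3}$, with $|\nabla\zeta|\le C/\sigma$. Put $w=\zeta(f^{2K}-f^K)/K$, so that $0\le w\le 1$. Both $w$ and $\nabla w$ vanish outside $B_t\cap\{f_K>0\}$. On this set $f^K\ge K/2$, so its $\mu$-measure is at most $2b$. By Lemma \ref{lem:f}(ii), estimate \eqref{eq:Cacc} and the inequality $f^{2K}\le2f^K$,
\[
\int|S\nabla w|\le C\sigma^{-1}b+\frac{Cb^{1/2}}K\Bigl(\sum_{k=K+1}^{2K}\int_{B_{t-\sigma/3}}S(\nabla f_k,\nabla f_k)\Bigr)^{1/2}\le C\sigma^{-1}b .
\]
If $x\in A$, then $f_{3K}(x)>0$, and $w=1$ on $B_{2^{-3K}}(x)$ by Lemma \ref{lem:f}(i). Hence $\Psi_w(x,2^{-3K})\ge c$. On the other hand, $\Psi_w(x,s)\le2bs^{2-n}$ for all $s$. Let $R=C_1b^\alpha$ with $C_1$ large. Then $R>2^{-3K}$, and $R\le1$ when $b$ is small. So \eqref{eq:weighted} yields
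\[
c\le\int_0^Rr^{2-n}\int_{B_r(x)}|S\nabla w|\,dr\qquad(x\in A).
\]
Integrate over $A$ against $\mu$, and use Fubini's theorem and \eqref{eq:Morrey}. This gives $\mu(A)\le CR\int|S\nabla w|$, which proves \eqref{eq:iso}.

\emph{Step 2: iteration.} For an integer $\ell\ge2$ we have $f^{\ell K}\le3\min(f,K)+\ell K\,\mathbf 1_{\{f\ge3K\}}$. Therefore
\[
b(\ell K,t-\sigma)\le C_2\ell^{-1}b(K,t)+C\sigma^{-1}b(K,t)^{1+\alpha},\qquad C_2=3k_0+3 .
\]
Fix $\beta<1$ with $\beta(1+\alpha)>1$. Then fix $\ell$ with $2C_2\ell^{-1}\le\ell^{-\beta}$ and $\ell^{\alpha\beta}\ge2$. Put $K_i=\ell^iK_0$, $t_i=9+2^{-i}$ and $b_i=b(K_i,t_i)$. If $b_i\le\ell^{-\beta i}b_0$, then
\[
b_{i+1}\le\bigl(C_2\ell^{-1}+C2^{i+1}b_i^\alpha\bigr)b_i\le\bigl(C_2\ell^{-1}+2Cb_0^\alpha\bigr)b_i .
\]
For large $K_0$ the last factor in parentheses is at most $\ell^{-\beta}$. By induction, $b_i\le\ell^{-\beta i}b_0$ for all $i$. Now \eqref{eq:iso}, with $t=9$ and $\sigma=1$, gives
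\[
\mu\bigl(B_8\cap\{f\ge3K_i\}\bigr)\le CK_i^{-\beta(1+\alpha)} .
\]
Hence $f$ is integrable on $B_8$. The bounds \eqref{eq:energy} follow from Proposition \ref{prop:quad}, estimate \eqref{eq:Cacc} and Lemma \ref{lem:f}(ii).
\end{proof}

\subsection{A capacity argument}
For an integer $\lambda\ge1$, let $\Sigma_\lambda$ be the set of $x\in\Sigma\cap\overline B_1$ such that
\begin{equation}\label{eq:Sl}
\Psi_{f^{\lambda k}}(x,2^{-k})\ge\tfrac12\ep_0\lambda k
\end{equation}
for all large $k$. By Lemma \ref{lem:f}(i), $\Sigma_1=\Sigma\cap\overline B_1$.

\begin{proposition}\label{prop:measure}
We have $\HH^{n-4}(\Sigma_\lambda)\le C/\lambda$, with $C$ independent of $\lambda$.
\end{proposition}

\begin{proof}
The set $\Sigma_\lambda$ is an increasing union of compact sets $F$, on each of which \eqref{eq:Sl} holds for all $k$ beyond a fixed index. Suppose $\HH^{n-4}(F)>a$. Then $F$ carries a finite measure $\mathfrak m$, of mass $|\mathfrak m|\ge c(n)a$, such that $\mathfrak m(B_r(y))\le r^{n-4}$ for all $y$ and all $r$ below some $r_0>0$. This form of Frostman's lemma follows from the existence of subsets of finite measure and the upper density theorem \cite[Chapters 6 and 8]{Mat}. For $n=4$, take a counting measure. It is thus enough to prove $|\mathfrak m|\le C/\lambda$.

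Apply \eqref{eq:weighted} with $w=f^{\lambda k}$, $s=2^{-k}$ and $t=1$, and integrate against $\mathfrak m$. By Proposition \ref{prop:L1},
\[
\lambda k|\mathfrak m|\le C|\mathfrak m|+C\int|S\nabla f^{\lambda k}|\sum_{i=0}^kI_i,\qquad I_i(y)=2^{i(n-3)}\mathfrak m(B_{2^{-i}}(y)).
\]
We have $I_i\le2^i$ for all but finitely many $i$. By \eqref{eq:Morrey}, $\int I_l\,d\mu\le C2^{-l}|\mathfrak m|$. Summing $\int I_iI_l\,d\mu$ over $i\le l\le k$, we find
\[
\int\Bigl(\sum_{i=0}^kI_i\Bigr)^2d\mu\le Ck|\mathfrak m|+C_{\mathfrak m},
\]
where $C_{\mathfrak m}$ does not depend on $k$. The Cauchy--Schwarz inequality and \eqref{eq:energy} give
\[
\lambda k|\mathfrak m|\le C|\mathfrak m|+C(\lambda k)^{1/2}\bigl(k|\mathfrak m|+C_{\mathfrak m}\bigr)^{1/2}.
\]
Divide by $k$ and let $k\to\infty$.
\end{proof}

\section{Holomorphic discs and rectifiability}\label{sec:rect}

\subsection{Families of discs}
In coordinates where an almost complex structure is close to the standard one, its holomorphic discs are the solutions of $\partial_{\bar z}v=A(v)\overline{\partial_zv}$, for a small smooth matrix function $A$. Let $\mathcal C$ be the Cauchy integral over the boundary of a disc and $\mathcal T$ the Cauchy--Green operator, so that $v=\mathcal Cv+\mathcal T\partial_{\bar z}v$.

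Following Nijenhuis--Woolf \cite{NW}, take $A$ to be the matrix of $j$ and solve
\[
\Gamma=(z,w+za)+\mathcal T\bigl(A(\Gamma)\overline{\partial_z\Gamma}\bigr)\qquad\text{on }\D_4
\]
by contraction, with parameters $w,a\in\C^{m-1}$, $|w|<6$, $|a|<2$. The solution $\Gamma(z,w,a)$ is smooth, $j$-holomorphic in $z$, and $C^3$-close to $(z,w+za)$. For each $|a|<1$, the variables $(z,w)$ are coordinates on a neighborhood of $B_2$. For $x=\Gamma(z,w,a)\in B_2$, put
\[
\gamma_{x,a}(\zeta)=\Gamma(z+\zeta,w,a),\qquad\zeta\in\D_1,
\]
and let $\ell_a(x)$ be the tangent line of this disc at $x$.

We have $\gamma_{x,a}(0)=x$, and $(\zeta,a)\mapsto\gamma_{x,a}(\zeta)$ is $C^2$-close to $x+\zeta(1,a)$. In polar coordinates for $\zeta$ and for $y-x$, it is therefore $C^1$-close to this model. It follows that it is a diffeomorphism from $\{\zeta\ne0\}$ onto a sector with vertex $x$, and that it carries $d\zeta\,da$ to a measure comparable to $\rho_x^{2-n}dy$ on that sector. This is the polar foliation of \cite{RT1,Bel}. We record three consequences.

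First, the lines $\ell_a(x)$ fill an open subset of the projective space of $T_xM$.

Second, let $U_t(x)=x+\{(z,w):t/16<|z|<t/2,\ |w|<|z|/2\}$. There is $\kappa>0$ such that, for $x\in\overline B_1$, $t\le1$, $|y-x|\le\kappa t$ and $F\ge0$,
\begin{equation}\label{eq:avg}
c\fint_{|a|<\frac14}\fint_{\frac t8<|\zeta|<\frac t4}F(\gamma_{y,a}(\zeta))\le\fint_{U_t(x)}F\le C\fint_{|a|<1}\fint_{\frac t{32}<|\zeta|<t}F(\gamma_{y,a}(\zeta)).
\end{equation}

Third, call $a$ \emph{good for $x$} if $\gamma_{x,a}(\D_1\setminus\{0\})$ misses $\Sigma$ and
\[
\mathcal E(x,a):=\int_{\D_1}\bigl(1+|\nabla(u\circ\gamma_{x,a})|^2\bigr)<\infty .
\]
For every $x\in B_2$, almost every $a$ is good, and
\begin{equation}\label{eq:discs}
\int_{|a|<1}\mathcal E(x,a)\,da\le C .
\end{equation}
Indeed, almost every punctured disc misses $\Sigma$, because $\HH^{n-2}(\Sigma)=0$. The tangent line of the disc contains a vector $\nabla\rho+O(\rho)$, and $du$ is conformal on complex lines. So $|\nabla(u\circ\gamma_{x,a})|\le C(|\partial_\rho u|+\rho|du|)$, and \eqref{eq:discs} follows from \eqref{eq:Morrey}. If $a$ is good for $x$, then $u\circ\gamma_{x,a}$ is a weakly $J$-holomorphic $H^1$ map of the disc. It therefore extends smoothly across $0$ \cite{Ye}.

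We also need a Jensen inequality for vector-valued functions.

\begin{lemma}\label{lem:Jensen}
Let $Z$ be a smooth, nowhere vanishing map from $\overline\D_t$ to a Hermitian vector space, with $|\partial_{\bar\zeta}Z|\le\Lambda|Z|$ for a function $\Lambda$. Let $\psi(r)$ be the mean of $\log|Z|^2$ over $|\zeta|=r$. Then, for $0<r\le t$,
\[
\psi(r)\le\psi(t)+C\Bigl(1+\int_{\D_t}\Lambda^2\Bigr)\log\frac{2t}r,\qquad
\psi(0)\le\psi(r)+C\Bigl(1+r^2\sup_{\D_r}\Lambda^2\Bigr),
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Put $\beta=\langle\partial_{\bar\zeta}Z,Z\rangle/|Z|^2$, so that $|\beta|\le\Lambda$. Let $\perp$ denote the projection onto $Z^\perp$. Direct differentiation gives
\[
\partial_\zeta\partial_{\bar\zeta}\log|Z|^2=2\operatorname{Re}\partial_\zeta\beta+\frac{|(\partial_\zeta Z)^\perp|^2-|(\partial_{\bar\zeta}Z)^\perp|^2}{|Z|^2}\ge2\operatorname{Re}\partial_\zeta\beta-\Lambda^2 .
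\]
Integration against $G=\log(t/\max(|\zeta|,r))$ yields $\psi(r)-\psi(t)\le C\int_{\D_t}(G\Lambda^2+|\nabla G|\Lambda)$. Since $\int|\nabla G|^2=2\pi\log(t/r)$, the first inequality follows. For the second, use $G=\log(r/|\zeta|)$ on $\D_r$.
\end{proof}

\subsection{Flat singular points}
Call $x\in\Sigma\cap B_1$ \emph{flat} if there are a smooth map $\tilde u$ from a neighborhood of $x$ into $N$, and regular points $x_i\to x$, such that $u$ and $\tilde u$ agree to infinite order at each $x_i$.

\begin{proposition}\label{prop:flat}
A flat point belongs to $\Sigma_\lambda$ for every $\lambda$. Hence the flat points form an $\HH^{n-4}$-null set.
\end{proposition}

\begin{proof}
In this proof, constants may depend on $x$ and $\tilde u$. Those written $C_p$ may also depend on an integer $p\ge1$, and those written $C$ may not.

The smooth tensor $d\tilde u\circ j-J\circ d\tilde u$ vanishes to infinite order at each $x_i$, and hence at $x$. Its norm $\epsilon(y)$ is therefore at most $C_p|y-x_i|^p$, uniformly in $i$, and at most $C_p|y-x|^p$. Extend $J$ by zero on the normal bundle of $N$, and set
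\[
\Xi(q,q')=(q-q')-iJ_{q'}(q-q')\in\C^L,\qquad Y=\Xi(u,\tilde u).
\]
Then $|\Xi(q,q')|\ge|q-q'|$. Along the diagonal of $N\times N$ the differential $d\Xi$ is complex linear, so its antilinear part is $O(|\Xi|)$. Along any of our discs $\gamma$, we thus have
\begin{equation}\label{eq:Y}
|\partial_{\bar\zeta}(Y\circ\gamma)|\le C\bigl(1+|\nabla(u\circ\gamma)|\bigr)|Y\circ\gamma|+C\,\epsilon\circ\gamma .
\end{equation}
Fix $t_0>0$ so small that the discs of radius $t_0$ centered near $x$ stay in a compact part of the domain of $\tilde u$. For $t\ll t_0$, put $F_t=\log(1+t^{-2p}|Y|^2)\ge0$.

\emph{Step 1: an integral bound.} Choose $x_i$ with $|x_i-x|\le\kappa t$, and let $a$ be good for $x_i$. The map $Z=(\zeta^{-p}\,Y\circ\gamma_{x_i,a},\,C_p)$ is smooth on $\overline\D_{t_0}$. If $C_p\ge1$ is large enough, then by \eqref{eq:Y} it satisfies the hypothesis of Lemma \ref{lem:Jensen} with $\Lambda=C(1+|\nabla(u\circ\gamma_{x_i,a})|)$. We have $\psi(t_0)\le C_p$, and $F_t\circ\gamma_{x_i,a}\le\log|Z|^2$ on $\D_t$. Hence, for $t/32<r<t$, the mean of $F_t\circ\gamma_{x_i,a}$ over $|\zeta|=r$ is at most $C_p+C\mathcal E(x_i,a)\log(1/t)$. By \eqref{eq:avg} and \eqref{eq:discs},
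\[
\fint_{U_t(x)}F_t\le C_p+C\log(1/t).
\]

\emph{Step 2: a pointwise bound.} Let $y\notin\Sigma$ with $|y-x|\le\kappa t$, and let $a$ be good for $y$. Apply both inequalities of Lemma \ref{lem:Jensen} to $Z=(t^{-p}\,Y\circ\gamma_{y,a},\,C_p)$. Take the outer radius $t'\in(t/8,t/4)$ and the inner radius $r=\min(c2^{-f(y)},t/8)$. By Lemma \ref{lem:f}(iii), $\Lambda\le C/r$ on $\D_r$. Therefore
\[
F_t(y)\le\fint_{|\zeta|=t'}F_t\circ\gamma_{y,a}+C_p+C\mathcal E(y,a)(1+f(y)).
\]
Average over $t'$ and $|a|<1/4$, and use \eqref{eq:avg}, \eqref{eq:discs} and Step 1. We obtain $F_t(y)\le C_p+C\log(1/t)+Cf(y)$. Thus
\begin{equation}\label{eq:close}
|u(y)-\tilde u(y)|\le C_p\,t^{p-C}\,2^{Cf(y)}\qquad\text{for }|y-x|\le\kappa t .
\end{equation}

\emph{Step 3: conclusion.} Fix $\lambda$, and let $y\in B_{2^{-k}}(x)$ satisfy $f(y)\le\lambda k$. On the ball about $y$ of radius $r=c4^{-\lambda k}$ we have $f\le\lambda k+C$ and $|\nabla du|\le C/r$. Use \eqref{eq:close} with $t=C2^{-k}$ and with $p$ large in terms of $\lambda$. For all large $k$ it gives $|u-\tilde u|\le r$ on this ball. By interpolation, $|du(y)|\le C$. Hence
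\[
\mu\bigl(B_{2^{-k}}(x)\cap\{f\le\lambda k\}\bigr)\le C2^{-kn}.
\]
On the rest of $B_{2^{-k}}(x)$ we have $f^{\lambda k}\ge\lambda k-k_0$. Since $\theta(x,2^{-k})>\ep_0$, inequality \eqref{eq:Sl} holds for all large $k$. The last assertion follows from Proposition \ref{prop:measure}.
\end{proof}

\subsection{Singular points of finite order}

\begin{proposition}\label{prop:finite}
For each $|a|<1$ there is a countable family $\mathcal F_a$ of smooth real functions, defined on open subsets of $M$, with the following property. If $x\in\Sigma\cap B_1$ is not flat and $a$ is good for $x$, then
\[
\Pi_a(x)=\bigcap\bigl\{\ker dF_x:\ F\in\mathcal F_a,\ F(x)=0\bigr\}
\]
contains $\ell_a(x)$ and is contained in a complex hyperplane of $T_xM$.
\end{proposition}

\begin{proof}
Use the coordinates $(z,w)$ given by $\Gamma(\cdot,\cdot,a)$, and regard $w$ as a real variable in $\R^{n-2}$.

\emph{Step 1: construction of $\mathcal F_a$.} Choose finitely many charts of $N$ whose unit balls cover $N$, each dilated so much that the matrix $A$ of $J$ is very small in $C^2$ on a large ball. Fix one chart and a disc $D$ in the $z$-plane with rational center and radius. In taking norms we rescale $D$ to the unit disc. Let $W$ be the open set of those $w$ for which $\partial D\times\{w\}$ misses $\Sigma$ and is mapped into the chart with $\|u(\cdot,w)\|_{C^{1,1/2}(\partial D)}<2$. For $w\in W$, the map
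\begin{equation}\label{eq:fill}
v\longmapsto\mathcal C\bigl(u(\cdot,w)\bigr)+\mathcal T\bigl(A(v)\overline{\partial_zv}\bigr)
\end{equation}
is a contraction of a fixed large ball of $C^{1,1/2}(\overline D)$. Its fixed point $\tilde u(\cdot,w)$ is a $J$-holomorphic disc with $\mathcal C(u-\tilde u)=0$. By the implicit function theorem it depends smoothly on $w$. By interior regularity, $\tilde u$ is smooth on $D\times W$.

Let $\mathcal F_a$ consist of the real components of the functions
\[
D\times W\ni(z,w)\longmapsto\partial_w^\beta(u-\tilde u)(z',w).
\]
Here $\beta$ is any multi-index, $z'$ runs through a countable dense subset of $\partial D$, and all the charts and discs are allowed. These functions do not depend on $z$, so $\ell_a(x)\subset\Pi_a(x)$.

\emph{Step 2: the leading term.} Let $x=(z_0,w_0)$ be as in the statement. The map $u_0=u(\cdot,w_0)$ extends smoothly across $z_0$. Choose a chart and a small disc $D\ni z_0$ such that $\overline D\times\{w_0\}$ meets $\Sigma$ only at $x$, $w_0\in W$, and $\|u_0\|_{C^{1,1/2}(\overline D)}<2$. Then $u_0$ is a fixed point of \eqref{eq:fill}, so $\tilde u(\cdot,w_0)=u_0$.

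For $z\in\overline D\setminus\{z_0\}$, let $P_k(z,\cdot)$ be the homogeneous term of degree $k$ in the Taylor series of $(u-\tilde u)(z,w_0+\cdot)$. We have $P_0=0$. Since $x$ is not flat, there is a first $k\ge1$ with $P:=P_k\not\equiv0$. Subtracting the equations for $u$ and $\tilde u$ along the discs, we find
\begin{equation}\label{eq:lin}
\partial_{\bar z}P=A(u_0)\overline{\partial_zP}+\bigl(dA(u_0)P\bigr)\overline{\partial_zu_0}\qquad\text{on }D\setminus\{z_0\}.
\end{equation}
Also $\mathcal CP=0$.

We claim that $P$ is unbounded as $z\to z_0$. Otherwise $P$ solves the elliptic system \eqref{eq:lin} weakly on $D$, and so is smooth there. Then $P=\mathcal T\partial_{\bar z}P$ is fixed by the derivative of the contraction \eqref{eq:fill} at $u_0$. This forces $P=0$, a contradiction. Choose $z_i\to z_0$ with $\|P(z_i,\cdot)\|\to\infty$, such that $P(z_i,\cdot)/\|P(z_i,\cdot)\|$ converges. The limit $P_*$ is a nonzero homogeneous polynomial of degree $k$.

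\emph{Step 3: $P_*$ is holomorphic.} The leaves are complex, so $j$ induces a complex structure $j_z$ on the quotient $\R^{n-2}$ of $T_{(z,w_0)}M$ by the leaf direction. For $X\in\R^{n-2}$, take the terms of degree $k-1$ in $w-w_0$ in the equation $du(jX)=J(u)\,du(X)$. Both $u-\tilde u$ and its $z$-derivatives are $O(|w-w_0|^k)$. Hence
\[
\partial_{j_zX}P-J(u_0)\,\partial_XP
\]
is the term of degree $k-1$ of $J(\tilde u)\,d\tilde u(X)-d\tilde u(jX)$, which is bounded near $z_0$. Dividing by $\|P(z_i,\cdot)\|$ and passing to the limit gives $\partial_{j_{z_0}X}P_*=J(u_0(z_0))\,\partial_XP_*$. Consequently $\{X:\partial_XP_*\equiv0\}$ is a proper complex subspace of $(\R^{n-2},j_{z_0})$.

Finally, let $X$ be the $w$-component of a vector in $\Pi_a(x)$. The functions of Step 1 with $|\beta|=k-1$ vanish at $x$. Hence $\partial_XP(z,\cdot)=0$ for $z\in\partial D$. The function $\partial_XP$ solves \eqref{eq:lin}, and so does its extension by zero across $\partial D$. By the Carleman similarity principle \cite[Section 2.3]{MS}, it vanishes on $D\setminus\{z_0\}$. Thus $\partial_XP_*\equiv0$, and $\Pi_a(x)$ lies in a proper complex subspace of $T_xM$.
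\end{proof}

\section{The self-intersection current}\label{sec:current}

In this section we assume $d\tau=0$. By Lemma \ref{lem:div}, all the preceding results apply.

We use a regularization of de Rham type. Choose finitely many compactly supported vector fields $W_i$ that span $TM$ near a given compact set; if $M$ is closed, take this set to be $M$. Let $\Phi_y$ be the time-one flow of $\sum y_iW_i$. Put
\[
R_r\beta=\int\Phi_{ry}^*\beta\ \varrho(y)\,dy ,
\]
where $\varrho$ is a smooth probability density with small support. The operator $R_r$ commutes with $d$ and preserves cohomology classes. On the set in question, $y\mapsto\Phi_y(x)$ is a submersion near $0$. So $R_r\beta$ is smooth there, and $\int F(\Phi_{ry}x)\varrho(y)\,dy\le Cr^{-n}\int_{B_r(x)}F$ for $F\ge0$.

\begin{lemma}\label{lem:Theta}
Along a sequence $r\to0$, the forms $R_r\tau\wedge\tau$ converge weakly to a closed, strongly positive $(2,2)$-current $\Theta$.
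\end{lemma}

\begin{proof}
The forms are closed, so it suffices to prove local bounds and positivity in the limit. At each point write $\tau=i\sum_{l=1}^m\xi_l\wedge\bar\xi_l$, with $(1,0)$-covectors $\xi_l$. Let $x'=\Phi_{ry}(x)$, and let $\xi_l'$ be the $(1,0)$-covector at $x$ with the same frame components as $\xi_l(x')$. In the frame, $d\Phi_{ry}=I+O(r)$. Therefore, at $x$,
\[
\Phi_{ry}^*\tau\wedge\tau=\sum_{l,l'}\beta_{ll'}\wedge\bar\beta_{ll'},\qquad
\beta_{ll'}=\xi_l'\wedge\xi_{l'}(x)+O\bigl(r\sqrt{e(x)e(x')}\bigr).
\]
The sum $\sum|\xi'_l\wedge\xi_{l'}(x)|^2$ is a constant multiple of $Q(T(x),T(x'))$. Choose $k$ with $r\le2^{-k}<2r$, and put $\epsilon_r(x)=e(x)\,r^{2-n}\mu(B_r(x))$. Then $R_r\tau\wedge\tau$ is a strongly positive $(2,2)$-form of norm at most $Cq_k$, plus an error of norm at most $C(\sqrt{q_k\epsilon_r}+\epsilon_r)$. By \eqref{eq:energy}, the functions $q_k$ are bounded in $L^1$. By \eqref{eq:Morrey} and dominated convergence, $\epsilon_r\to0$ in $L^1$.
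\end{proof}

Let $\nu=\Theta\wedge\Omega$ be the mass measure of $\Theta$. The almost monotonicity formula for closed positive currents (see \cite[Proposition 1]{PR} and \cite[Proposition 1]{Bel}) states that
\begin{equation}\label{eq:Lelong}
s^{4-n}\nu(B_s(x))\le C\,t^{4-n}\nu(B_t(x)),\qquad s\le t\le1,
\end{equation}
with a geometric constant $C$. For $m=2$ this is trivial.

\begin{proposition}\label{prop:Lelong}
There is a geometric constant $c>0$ such that $\nu(B_t(x))\ge c\,t^{n-4}$ for all $x\in\Sigma\cap B_1$ and $t\le1$. Moreover, for $x\in B_1\setminus\Sigma$,
\begin{equation}\label{eq:Wolff}
f(x)\le C+C\int_0^1r^{3-n}\nu(B_r(x))\,dr .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a primitive of $\tau$.} Let $\chi$ be a cutoff supported in $B_7$ and equal to $1$ on $B_6$. Let $v=1+\int\mathcal G(\cdot,y)\chi(y)\,d\mu(y)$, where $\mathcal G$ is the positive Dirichlet Green function of $B_{50}$. On $B_5$, the definition of $f$ and Lemma \ref{lem:f}(iv) give
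\[
c f\le v\le C(1+f),
\]
with $c$ geometric. In particular $v\in L^1(B_5,\mu)$, by Proposition \ref{prop:L1}.

Let $\mathcal P$ be a properly supported parametrix of the Hodge Laplacian. Since $d\tau=0$, the form $\tau-d\mathcal Pd^*(\chi\tau)$ is smooth and closed on $B_6$, and so has a smooth primitive there. Equation \eqref{eq:div} says that $\operatorname{div}T=de+O(e)$. Hence $d^*(\chi\tau)=-d^c(\chi e)+O(e\mathbf 1_{B_7})$. The principal symbol of $\mathcal P$ is scalar, so $\mathcal Pd^c-d^c\mathcal P$ has order $-2$. Operators of order $-2$ have kernels $O(\rho^{2-n})$, and $\mathcal P(\chi e)-v$ is smooth. We conclude that
\[
\tau=d(b-d^cv)\quad\text{on }B_5,\qquad\text{for a $1$-form $b$ with }|b|\le Cv .
\]

\emph{Step 2: a formula for $\nu$.} Put $v_r=R_rv$. On $B_4$ we have $v_r\le Cv$, and $v_r\to v$ off $\Sigma$. By \eqref{eq:Morrey},
\[
|R_rd^cv-d^cv_r|\le Cr\fint_{B_r(\cdot)}|\nabla v|\le C .
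\]
Thus $R_r\tau=d(b_r-d^cv_r)$ with $|b_r|\le Cv$. Let $\zeta\in C^\infty_c(B_4)$ and $\beta=d(\zeta\Omega)$. The action $j^*$ of $j$ on forms fixes $\tau$ and all forms of top degree, and $j^*d^cv_r=dv_r$. Using $d\tau=0$ twice, we obtain
\[
\int\zeta\,R_r\tau\wedge\tau\wedge\Omega=\int(b_r-d^cv_r)\wedge\tau\wedge\beta=\int b_r\wedge\tau\wedge\beta+\int v_r\,\tau\wedge d(j^*\beta).
\]
Here $d(j^*\beta)=-dd^c\zeta\wedge\Omega+O(|\zeta|+|\nabla\zeta|)$, and $d^c\zeta=\iota_{\nabla\zeta}\omega$. By \eqref{eq:wedge} and dominated convergence,
\begin{equation}\label{eq:nu}
\Bigl|\int\zeta\,d\nu+\int v\langle S,\nabla^2\zeta\rangle\Bigr|\le C\int v\,(|\zeta|+|\nabla\zeta|)\,d\mu .
\end{equation}

\emph{Step 3: a mean value inequality.} For $x\in B_1$ and $s\le1$, take $\zeta=\int_\rho^\infty r\varphi(r/s)\,dr$. Then $\nabla\zeta=-X_{x,s}$ and $0\le\zeta\le s^2\varphi(\rho/s)$. By \eqref{eq:radial} and \eqref{eq:nu},
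\[
-s\,\partial_s\Psi_v(x,s)\le s^{4-n}\nu(B_s(x))+Cs\,\Psi_v(x,s).
\]
Hence, for $s\le t\le1$,
\begin{equation}\label{eq:mean}
\Psi_v(x,s)\le\exp(Ct)\Bigl(\Psi_v(x,t)+\int_s^tr^{3-n}\nu(B_r(x))\,dr\Bigr).
\end{equation}
If $f_k(x)>0$, Lemma \ref{lem:f}(i) gives $\Psi_v(x,2^{-k})\ge c(k-k_0)$, with $c$ geometric. For $x\notin\Sigma$, the choices $k=\lceil f(x)\rceil$ and $t=1$ give \eqref{eq:Wolff}. For $x\in\Sigma$, put $s=2^{-k}$ in \eqref{eq:mean}, divide by $k$, and let first $k\to\infty$ and then $t\to0$. This yields $\limsup_{r\to0}r^{4-n}\nu(B_r(x))\ge c$, with $c$ geometric. Now apply \eqref{eq:Lelong}.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}
We use only \eqref{eq:div}. The assertions are local, so it suffices to consider $\Sigma\cap B_1$. Part (i) is Proposition \ref{prop:measure} with $\lambda=1$.

For (ii), recall that for each $x$ almost every $a$ is good. By (i) and Fubini's theorem, there is a countable dense set $\mathcal D$ of parameters such that, for $\HH^{n-4}$-almost every $x\in\Sigma\cap B_1$, every $a\in\mathcal D$ is good for $x$. By Proposition \ref{prop:flat}, almost every such $x$ is not flat. Fix a point with both properties.

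Take $a\in\mathcal D$. By Proposition \ref{prop:finite}, $\Pi_a(x)$ lies in a complex hyperplane $H$. Choose $a'\in\mathcal D$ with $\ell_{a'}(x)\not\subset H$. Then $\Pi_{a'}(x)$ lies in a complex hyperplane $H'$ containing $\ell_{a'}(x)$, so $H'\ne H$.

Among the functions in $\mathcal F_a\cup\mathcal F_{a'}$ that vanish at $x$, choose a maximal family with independent differentials at $x$. Let $Y$ be the set where these functions vanish and have independent differentials. It is a smooth submanifold through $x$, and
\[
T_xY=\Pi_a(x)\cap\Pi_{a'}(x)\subset H\cap H' .
\]
Only countably many submanifolds arise in this way. Those of dimension less than $n-4$ are $\HH^{n-4}$-null. For the others, $T_xY=H\cap H'$ is a complex subspace of real dimension $n-4$. \qed

\subsection{Proof of Theorem \ref{thm:symp}}
Suppose first that $u$ is stationary. By Theorem \ref{thm:main}, $\HH^{n-3}(\Sigma)=0$. Cover a compact part of $\Sigma$ by finitely many balls with $\sum r_i^{n-3}$ arbitrarily small. By \eqref{eq:Morrey}, the usual cutoff $\chi$ vanishing on these balls satisfies $\int|\nabla\chi|\,d\mu\le C\sum r_i^{n-3}$. Since $\tau$ is smooth and closed off $\Sigma$, it follows that $d\tau=0$ on $M$.

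We may therefore assume $d\tau=0$. By Lemma \ref{lem:div}, the proof of Theorem \ref{thm:main} applies to $u$.

(i) By Proposition \ref{prop:Lelong}, a $2r$-separated subset of $\Sigma\cap B_1$ has at most $C\nu(B_2)r^{4-n}$ points, for $r\le1$. Taking a maximal such subset gives
\begin{equation}\label{eq:tube}
\vol\bigl(B_r(\Sigma\cap B_1)\bigr)\le C\nu(B_2)\,r^4 ,
\end{equation}
with $C$ geometric. A finite covering of $K$ proves (i) for small $r$, and the estimate is trivial for the remaining $r$.

(ii) We follow Hedberg's argument for Riesz potentials. Put $\mathsf M(x)=\sup_{r\le1}r^{2-n}\nu(B_r(x))$. Vitali's covering lemma and \eqref{eq:Morrey} give $\mu(B_1\cap\{\mathsf M>s\})\le C/s$. By \eqref{eq:Lelong},
\[
r^{4-n}\nu(B_r(x))\le\min\bigl(C,r^2\mathsf M(x)\bigr).
\]
So \eqref{eq:Wolff} yields $f\le C\log(2+\mathsf M)$. Hence $2^{\ep f}\in L^1(B_1,\mu)$ for some $\ep>0$. Since $|du|\le C2^f$, we get $du\in L^{2+\ep}(B_1)$.

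(iii) In this case $\Theta$ is defined on all of $M$. The form $\Omega$ is closed and $R_r\tau$ is cohomologous to $\tau$. Therefore
\[
\nu(M)=\bigl\langle[\tau]^2\smile[\Omega],[M]\bigr\rangle\le C\|\tau\|_{L^1}^2\le CE(u)^2 .
\]
Summing \eqref{eq:tube} over a fixed finite covering proves (iii) for $r$ below a geometric radius. If $\Sigma\neq\emptyset$, then $\nu(M)\ge c$ by Proposition \ref{prop:Lelong}, and the estimate for larger $r$ follows. \qed

\subsection{Proof of Proposition \ref{prop:example}}
Choose a quasi-Fuchsian closed surface group $G\subset PSL(2,\C)$ whose limit set $\Lambda$ has Hausdorff dimension greater than $\delta$. Such groups are found near a degenerate boundary group \cite{BJ}. Since $G$ is convex cocompact and is not a lattice, $\Lambda$ is Ahlfors regular of dimension less than $2$ \cite{Sul}.

Through $SL(2,\C)\subset GL(2,\mathbb H)$, the group $G$ acts holomorphically on $\CP^3$ and conformally on $\mathbb{HP}^1=S^4$. The twistor projection $\pi:\CP^3\to S^4$ is equivariant. The action on $S^4\setminus\Lambda$ is free, properly discontinuous and cocompact. So $N=\pi^{-1}(S^4\setminus\Lambda)/G$ is a compact complex threefold.

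Take a plane $\CP^2\subset\CP^3$ containing the fiber over a point $p\notin\Lambda$. Away from that fiber, $\pi$ maps the plane diffeomorphically onto $S^4\setminus\{p\}$. Hence $\Lambda'=\CP^2\cap\pi^{-1}(\Lambda)$ is a diffeomorphic copy of $\Lambda$. Let $u:\CP^2\setminus\Lambda'\to N$ be the restriction of the quotient map.

Let $K\subset S^4\setminus\Lambda$ be a compact set that meets every orbit. If $\gamma\in G$ and $\gamma y\in K$, then $\dist(y,\Lambda)\le C\|\gamma\|^{-2}$. Indeed, apart from finitely many $\gamma$, the map $\gamma^{-1}$ contracts by the factor $C\|\gamma\|^{-2}$ outside a ball of fixed small radius centered on $\Lambda$. The complement of this ball contains both $K$ and a point of $\Lambda$. The Lipschitz constant of $\gamma$ on $\CP^3$ is at most $C\|\gamma\|^2$. It follows that $|du|\le C/\dist(\cdot,\Lambda')$.

Since $\Lambda'$ has Minkowski dimension less than $2$, the map $u$ belongs to $H^1(\CP^2,N)$ and is weakly holomorphic. Every neighborhood of a point of $\Lambda$ contains a translate of $K$, so $u$ has no continuous extension to any point of $\Lambda'$. Thus $\sing(u)=\Lambda'$. \qed

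\end{document}
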